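\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\def\E{\mathbb E}
\def\R{\mathbb R}
\def\F{\mathbb F}
\def\1{\mathbf 1}
\def\Ext{\mathrm{Ext}}

\begin{document}
\title{Explicit Almost Euclidean Subspaces for Detection When Arbitrary Data are Missing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study subspaces of $\R^n$ on which the $\ell_1$ and $\ell_2$ norms are nearly proportional. No choice of half the entries can hide a vector of such a subspace. Random subspaces have this property, and finding explicit ones is a long-standing problem. We construct, in deterministic polynomial time, subspaces of dimension $r$ and distortion $1+o(1)$ with redundancy $n/r\le\exp((\log\log\log r)^{1+o(1)})$. Indyk's construction has redundancy $\exp(O((\log\log r)^2))$. We also obtain constant redundancy from $2^{(\log r)^\eta}$ random bits for any $\eta>0$, where earlier constructions used $r^\eta$ bits. Both results follow from an explicit uncertainty principle that holds at nearly linear sparsity.
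\end{abstract}

\section{Introduction}

Balzano, Recht and Nowak \cite{BRN} showed that membership in a subspace $S$ can be tested from an incomplete vector, because the residual on the observed entries tracks the full residual. Their theorem needs the observed entries to be random, and it needs both $S$ and the residual to be incoherent. In the monitoring problems that motivate it, outages may be correlated and anomalies may be localized.

If a signal in $\R^r$ can be encoded before it is stored or sent, these assumptions can be removed at the price of observing more entries. One maps it isometrically into an $r$-dimensional subspace $E\subset\R^n$ such that
\begin{equation}\label{eq:euclid}
(1-\varepsilon)\sqrt{2n/\pi}\,\|v\|_2\le\|v\|_1\le(1+\varepsilon)\sqrt{2n/\pi}\,\|v\|_2\qquad\text{for all }v\in E .
\end{equation}
Such \emph{almost Euclidean} subspaces give erasure-robust frames in the sense of \cite{FM}. A random subspace works with constant redundancy $n/r$ \cite{FLM,Kashin}, but no efficient way to verify a random choice is known. An explicit construction is a well-known open problem \cite{JS,Szarek}.

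Indyk \cite{Indyk} obtained distortion $1+o(1)$ explicitly with redundancy $\exp(O((\log\log r)^2))$. Guruswami, Lee and Razborov \cite{GLR} obtained redundancy $1+o(1)$, but with distortion $(\log r)^{O(\log\log\log r)}$. With $r^\eta$ random bits, constant redundancy is possible with constant distortion \cite{GLW}, and also with distortion $1+\varepsilon$ \cite{IS}.

This paper asks how much redundancy, or how much randomness, an efficient construction really needs. We reduce each at least exponentially. With no randomness, redundancy $\exp((\log\log\log r)^{1+o(1)})$ suffices. This is far below every power of $\log r$. With constant redundancy, $2^{(\log r)^\eta}$ random bits suffice.

Section~\ref{sec:spread} describes the approach. Section~\ref{sec:main} states the main theorem and derives it from an uncertainty principle. Section~\ref{sec:up} proves that principle from three lemmas, whose proofs are in the Appendix. Section~\ref{sec:disc} discusses the method and its limits, and Section~\ref{sec:detect} returns to detection.

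\section{Spreading Energy over the Coordinates}\label{sec:spread}

Logarithms are in base two, and $C$ denotes an absolute constant that may change from line to line. A matrix is \emph{explicit} if a deterministic polynomial-time algorithm computes it to any inverse polynomial accuracy. Distances between distributions are in total variation.

Let $\Phi:\R^r\to\R^n$ be a linear isometry. For a unit vector $z$, the squared entries of $\Phi z$ form a probability distribution, and we call the mass of a set of coordinates its \emph{energy}. Suppose the coordinates are divided into blocks of equal size. We call $\Phi$ \emph{$\varepsilon$-flat} if, for every unit $z$, the block energies are within $\varepsilon$ of uniform. This is the metric uncertainty relation of \cite{FHS}.

A map $\Ext:\{0,1\}^g\times\{0,1\}^\lambda\to\{0,1\}^{\kappa'}$ is a \emph{$(\kappa,\varepsilon)$-extractor} if its output is within $\varepsilon$ of uniform whenever the first argument has all probabilities at most $2^{-\kappa}$ and the second, the \emph{seed}, is uniform and independent.

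Indyk's method has two steps. An uncertainty principle spreads the energy over about $\sqrt r$ coordinates. An extractor then sorts the coordinates into buckets of equal energy, and the method is repeated inside each bucket. There are $O(\log\log r)$ rounds, and each makes one copy of the vector for every seed.

We keep this outline and reduce both costs. Our uncertainty principle spreads the energy over $r2^{-(\log r)^{1-c}}$ coordinates, so $O(\log\log\log r)$ rounds suffice. In place of copying, we generate the seed by applying a much smaller flat isometry.

\section{Main Theorem}\label{sec:main}

\begin{theorem}\label{thm:main}
The following hold for all sufficiently large $r$.

(a) There is an explicit $r$-dimensional subspace $E\subset\R^n$ that satisfies \eqref{eq:euclid} with $\varepsilon=o(1)$ and
$$n\le r\exp\left((\log\log\log r)^{1+o(1)}\right).$$

(b) Fix $\varepsilon,\eta>0$. A polynomial-time algorithm that uses at most $2^{(\log r)^\eta}$ random bits produces an $r$-dimensional subspace of $\R^n$, with $n\le C(\varepsilon,\eta)\,r$, that satisfies \eqref{eq:euclid} with probability at least $0.9$.
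\end{theorem}

The main ingredient is the following uncertainty principle.

\begin{theorem}\label{thm:up}
There is an absolute constant $c>0$ with the following property. Let $r$ be large, $b=\log r$, and let $1\le t\le b^c$ be an integer. There is an explicit isometry $\Phi:\R^r\to\R^n$ with $n\le Ctr$ such that, for every unit $z$, every set of at most $r2^{-b^{1-c}}$ coordinates of $\Phi z$ has energy at most $C/t$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a large integer $t$. All flat isometries below have blocks of size $t^2$.

\emph{One step.} Let $b=\log r\ge t^{1/c}$. Put $\lambda=\lceil C\log^4b\rceil$ and $r_1=2^\lambda t^3$. Suppose $\Phi_1$ is an $\varepsilon_1$-flat isometry on $\R^{r_1}$ with redundancy $\rho_1$. It has $A_1=\rho_1r_1/t^2\ge2^\lambda t$ blocks.

Apply Theorem~\ref{thm:up}, pad with zeros, and split the coordinates into $2^g$ groups of size $r_1$, where $2^gr_1\le Ctr$. Let $\kappa=\lfloor b-b^{1-c}-\log r_1\rfloor$. Fewer than $2^\kappa$ groups have energy above $2^{-\kappa}$, so together they have energy at most $C/t$. The group energies are therefore within $C/t$ of a distribution $\pi$ whose probabilities are at most $2^{-\kappa}$.

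Apply $\Phi_1$ to every group. The energies of the pairs (group, $\alpha$), $\alpha\in[A_1]$, are within $\varepsilon_1+C/t$ of the distribution $\pi\times\text{uniform}$. For uniform $\alpha$, the residue $\alpha\bmod2^\lambda$ is within $1/t$ of uniform.

Send each pair to the bucket $\Ext(\text{group},\alpha\bmod2^\lambda)\in\{0,1\}^\kappa$, using the extractor of Theorem~\ref{thm:ext}(ii) with error $1/t$. The bucket is within $2/t$ of uniform under $\pi\times\text{uniform}$, and also under the uniform distribution on pairs. By the second fact, at most a $2/t$ fraction of the buckets receive more than twice the average number of pairs. By the first, these buckets have probability at most $4/t$ under $\pi\times\text{uniform}$. Move their surplus pairs to buckets that have room. This assignment does not depend on $z$, and the bucket energies are within $\varepsilon_1+C/t$ of uniform.

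After padding, every bucket has dimension
$$r_2=2\cdot2^{g-\kappa}\rho_1r_1\le Ct\rho_1r_1\,2^{b^{1-c}} .$$
Apply to every bucket an $\varepsilon_2$-flat isometry on $\R^{r_2}$ with redundancy $\rho_2$. The result is an $(\varepsilon_1+\varepsilon_2+C/t)$-flat isometry on $\R^r$ with redundancy at most $Ct\rho_1\rho_2$.

\emph{The recursion.} We recurse on $r_1$ and $r_2$ until the logarithm of the dimension is at most a threshold $b_0\ge t^{1/c}$. At a leaf we use Theorem~\ref{thm:dv}(i), which has redundancy $O(t^5)$. It is $(2/t)$-flat, because distributions $p,p'$ have distance at most $(1-(\sum_\alpha\sqrt{p_\alpha p'_\alpha})^2)^{1/2}$. If the recursion tree has $\nu$ nodes, the final isometry is $(C\nu/t)$-flat and has redundancy $t^{O(\nu)}$.

We claim that both children of a node satisfy $\log r_i\le b^{1-c/2}$. This gives depth $O(\log\log b)$, and hence $\nu\le(\log b)^{O(1)}$. The claim is clear for $r_1$. By induction $\log\rho_1\le(\log b)^{O(1)}$, which gives the claim for $r_2$.

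For a better count, let $\nu(b)$ be the largest tree size for dimensions up to $2^b$. Following the branch of second children gives
$$\nu(b)\le O(\log\log b)\,\bigl(1+\nu(C\log^4b)\bigr).$$
Use this twice and then use the crude bound. With $L=\log\log\log r$ we get $\nu\le L(\log L)^{O(1)}$.

\emph{From flatness to \eqref{eq:euclid}.} Suppose a unit vector has $A$ blocks $y_\alpha$ whose energies are within $\varepsilon'$ of uniform. Since $\sqrt{pp'}\ge\min(p,p')$, we have $(1-\varepsilon')\sqrt A\le\sum_\alpha\|y_\alpha\|_2\le\sqrt A$. Applying Theorem~\ref{thm:dv}(ii) to every block gives \eqref{eq:euclid} with $\varepsilon=C\nu/t$ and $n/r\le t^{O(\nu)}$.

For (a), take $t=\lceil L^2\rceil$ and $b_0=t^{1/c}$. The subspaces supplied by Theorem~\ref{thm:dv} lie in dimension $2^{L^{O(1)}}=(\log r)^{o(1)}$. They can be found in time polynomial in $r$ by searching over discretized matrices and checking each on a net.

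For (b), take $b_0=(\log r)^{\eta/2}$. Then $\nu$ is bounded in terms of $\eta$, and we take $t$ to be a large multiple of $\nu/\varepsilon$. We draw the at most $\nu+1$ small subspaces at random. This uses $2^{O(b_0)}$ bits and fails with probability at most $(\nu+1)/t$.
\end{proof}

\section{The Uncertainty Principle}\label{sec:up}

We work with vectors indexed by $G=\F_2^k$, where $k$ is large. For $X\subset G$, let $\Pi_X$ be the coordinate projection onto $X$. Given a subspace $K\subset G$, we call $X$ \emph{$K$-invariant} if $X+K=X$. We call it \emph{$K$-separated} if no two distinct points of $X$ differ by an element of $K$.

We identify a real function $f(\xi)$ on $G$ with the matrix whose $(a,a')$ entry is $\hat f(a+a')$, where $\hat f(a)=\E_\xi f(\xi)(-1)^{a\cdot\xi}$. This is multiplication by $f$ in the Hadamard basis. Such matrices commute, and $\|f\|=\max|f|$. For a unit vector $v$, the number $\langle v,fv\rangle$ is the mean of $f(\xi)$ when $\xi$ is drawn according to the squared Hadamard coefficients of $v$. The \emph{spectrum} of $f$ is the support of $\hat f$. If it lies in a subspace $K$, then $f$ commutes with $\Pi_X$ for every $K$-invariant $X$.

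Let $c_0>0$ be a small constant. Put $\gamma=k^{-c_0}$ and $\Delta=\gamma k$, and let $t\le k^{c_0}$.

\begin{lemma}\label{lem:hash}
For $\ell\le\Delta/8$ there are explicit subspaces $K_y\subset G$, $y\in\{0,1\}^\ell$, of dimension at least $\Delta/4$, with the following property. Let $U$ be a subspace and let $X$ be a $U$-invariant set with $|X|\le2^{k-\Delta/2}$. Then there are $U$-invariant sets $X_y\subset X$ such that $X_y$ is $K_y$-separated, and each point of $X$ lies in $X_y$ for all but a fraction $\epsilon(\ell)=4k^22^{-\gamma\ell/8}$ of the strings $y$.
\end{lemma}

We fix an ordered basis of each $K_y$, and one choice of the sets $X_y$ for each $X$, $U$ and $\ell$.

\emph{Parameters.} Let $q=20001$ and define, in this order,
\begin{gather*}
h=\lceil\log_{5/4}(256/\gamma)\rceil,\qquad p=\lceil2^{h+6}/\gamma\rceil,\qquad R=2^{-h}\Delta/64,\qquad \ell_0=\lceil24\gamma^{-1}\log k\rceil,\\
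w=2^{2\ell_0},\qquad T=w^{100p},\qquad s_0=4^{h+2}p\log T,\qquad M=s_0q^h .
\end{gather*}
Theorem~\ref{thm:ext}(i) gives a $(2\ell_0,1/40)$-extractor $\Ext:[T]\times[u]\to\{0,1\}^{\ell_0}$ with $u=(\log T)^{O(1)}$ seeds. Put
$$\Gamma=tpu,\qquad\ell=\lceil400\gamma^{-1}(pM+\Gamma+\log k)\rceil,\qquad D=ud,$$
where $d$ is the largest even integer with $Mud\le\Delta/4$. The numbers $p$, $\log T$, $M$, $\Gamma$ and $\ell$ are all $k^{O(c_0)}$. We choose $c_0$ so that they and $1/\gamma$ are at most $k^{1/10}$. Then $d\ge\sqrt k$, and
\begin{equation}\label{eq:par}
\Delta/8\le MD\le\Delta/4,\qquad 2p\,(0.4)^hMD\le\Delta/4,\qquad pR\ge k,\qquad\Gamma^2\ell+\Gamma+\log T+100pM\le D/20 .
\end{equation}

\emph{A Boolean function.} For $z\in\{\pm1\}^q$ let
$$\psi(z)=\sqrt2\,\sin\Bigl(\frac\pi4\sum_{l}z_l\Bigr).$$
Since $q$ is odd, $\psi$ takes the values $\pm1$. Compose $\psi$ with itself along a $q$-ary tree of depth $h$. Let $\Psi:\{\pm1\}^M\to\{\pm1\}$ be the product of $s_0$ copies of this composition on disjoint variables.

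\emph{The functions $F_{j,i}$.} Let $j\in[tp]$ and $i\in[T]$. The index $j$ owns the $u$ \emph{chains} $e=(j-1)u+1,\dots,ju$. For each of them and each $\xi\in G$, define strings $y_{e,0},\dots,y_{e,\Gamma}$ as follows. Start from $y_{e,0}=\Ext(i,e-(j-1)u)$. For $s\ge1$, let $y_{e,s}\in\{0,1\}^\ell$ list the inner products of $\xi$ with the first $\ell$ basis vectors of $K_{y_{e,s-1}}$.

Chain $e$ is read at step $e$. Split the first $Md$ basis vectors of $K_{y_{e,e}}$ into $M$ groups of size $d$. If $b_1,\dots,b_d$ is the $l$-th group, let
$$z_{e,l}(\xi)=(-1)^{(b_1\cdot\xi)(b_2\cdot\xi)+\dots+(b_{d-1}\cdot\xi)(b_d\cdot\xi)} .$$
The $M$ \emph{input bits} of $F_{j,i}$ are the products $\prod_ez_{e,l}$ over the chains of $j$, for $l\in[M]$. The function $F_{j,i}:G\to\{\pm1\}$ is $\Psi$ applied to these bits.

\emph{Clean indices.} Let $|X|\le2^{k-\Delta}$, and take the sets $X_y$ of Lemma~\ref{lem:hash} with $U=0$ and length $\ell_0$. Call $i\in[T]$ \emph{clean} at $a\in X$ if $a\in X_{\Ext(i,e)}$ for at least $19u/20$ of the values $e\in[u]$. Since $\epsilon(\ell_0)\le1/40$, fewer than $w$ indices fail to be clean at a given point. Otherwise the uniform distribution on $w$ of them would violate the extractor property. Let $P_i$ project onto the points of $X$ at which $i$ is not clean. Then
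\begin{equation}\label{eq:few}
\sum_{i\in[T]}P_i\preceq w\,\Pi_X .
\end{equation}

The next lemma handles clean indices, and the one after it handles the rest.

\begin{lemma}\label{lem:clean}
Let $|X|\le2^{k-\Delta}$, let $J\subset[tp]$ with $1\le|J|\le2p$, and let $i_j\in[T]$ for $j\in J$. Let $X^0$ be the set of points of $X$ at which all the $i_j$ are clean. Then
$$\Bigl\|\Pi_{X^0}\prod_{j\in J}F_{j,i_j}\,\Pi_{X^0}\Bigr\|\le T^{-p-1}.$$
\end{lemma}

\begin{lemma}\label{lem:absorb}
Let $|X|\le2^{k-2\Delta}$ and $j\in[tp]$. There is a set $X^-\subset G$ with $|X^-|\le2^{-R}|X|$ such that, for all vectors $v_1,\dots,v_T$ supported on $X$,
$$\Bigl\|(I-\Pi_{X^-})\frac1{\sqrt T}\sum_iF_{j,i}v_i\Bigr\|_2\le\theta\Bigl(\sum_i\|v_i\|_2^2\Bigr)^{1/2},\qquad\theta=2\sqrt{w/T}.$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:up}]
\emph{Step 1: products vanish on sparse sets.} For each $j$ let $\sigma_j=\sum_ia_{j,i}F_{j,i}$, with any coefficients $a_{j,i}=\pm T^{-1/2}$ for which $\|\sigma_j\|\le\Lambda:=2\sqrt k$. Write $\sigma_J=\prod_{j\in J}\sigma_j$. We claim that, for $|J|\le2p$,
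\begin{equation}\label{eq:prod}
\|\Pi_{X'}\sigma_J\Pi_X\|\le w^{|J|-40p}\qquad\text{if }|X|,|X'|\le2^{k-2\Delta}\text{ and }|X||X'|<2^{R|J|}.
\end{equation}
We use induction on $|J|$. If $J$ is empty, then so is $X$ or $X'$.

Otherwise, define the $P_i$ relative to $X\cup X'$. For $A\subset J$ and a tuple $\mathbf i=(i_j)$, let $P_{\mathbf i,A}=\prod_{j\in A}P_{i_j}$. Let $F_{\mathbf i}$ be the product of $a_{j,i_j}F_{j,i_j}$ over the coordinates of $\mathbf i$, and for $\mathbf i\in[T]^J$ let $Q_{\mathbf i}=\prod_{j\in J}(I-P_{i_j})$. Expanding both copies of $Q_{\mathbf i}$ gives
$$\sum_{\mathbf i\in[T]^J}\Pi_{X'}Q_{\mathbf i}F_{\mathbf i}Q_{\mathbf i}\Pi_X=\sum_{A,A'\subset J}(-1)^{|A|+|A'|}Z_{A,A'},$$
where
$$Z_{A,A'}=\sum_{\mathbf i\in[T]^{A\cup A'}}\Pi_{X'}P_{\mathbf i,A'}\,F_{\mathbf i}\,\sigma_{J\setminus(A\cup A')}\,P_{\mathbf i,A}\Pi_X .$$
By Lemma~\ref{lem:clean}, the left side has norm at most $T^{|J|/2}T^{-p-1}\le1/T$. The term $Z_{\emptyset,\emptyset}$ is the one we want, so we bound the others.

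Suppose $A\cap A'\ne\emptyset$. For unit vectors $v,v'$, Cauchy--Schwarz and \eqref{eq:few} give
$$|\langle v',Z_{A,A'}v\rangle|\le\Lambda^{|J|}T^{-|A\cup A'|/2}\bigl(T^{|A\setminus A'|}w^{|A'|}\bigr)^{1/2}\bigl(T^{|A'\setminus A|}w^{|A|}\bigr)^{1/2}\le(\Lambda w)^{|J|}T^{-1/2}.$$

Suppose $A$ and $A'$ are disjoint, with $s=|A|+|A'|\ge1$. For unit vectors $v,v'$ supported on $X,X'$,
$$\langle v',Z_{A,A'}v\rangle=\langle Y_{A'}v',\sigma_{J\setminus(A\cup A')}Y_Av\rangle,\qquad Y_Av=\sum_{\mathbf i\in[T]^A}F_{\mathbf i}P_{\mathbf i,A}v .$$
Measure a family of vectors by the square root of the sum of their squared norms. By \eqref{eq:few}, the family $(P_{\mathbf i,A}v)_{\mathbf i}$ has size at most $w^{|A|/2}$. Carry out the sum over one coordinate $i_j$. By Cauchy--Schwarz this does not increase the size. By Lemma~\ref{lem:absorb}, restricting the new family to $X^-$ changes it by at most $\theta w^{|A|/2}$. Repeat this for each $j\in A$, starting each time from the set just obtained.

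It follows that $Y_Av$ is within $|A|\theta w^{|A|/2}$ of a vector supported on at most $2^{-R|A|}|X|$ points, and both vectors have norm at most $w^{|A|/2}$. The same holds for $Y_{A'}v'$. The two new supports satisfy the hypothesis of \eqref{eq:prod} for $J\setminus(A\cup A')$. Hence
$$\|Z_{A,A'}\|\le w^{s/2}\,w^{|J|-s-40p}+2p\theta(\Lambda w)^{|J|}.$$
There are at most $(4p)^s$ such pairs for each $s$, and at most $4^{2p}$ pairs in all. Since $w\ge k^{48}$ and $T=w^{100p}$,
$$\|Z_{\emptyset,\emptyset}\|\le\frac1T+2p\theta(4\Lambda w)^{2p}+w^{|J|-40p}\sum_{s\ge1}\Bigl(\frac{4p}{\sqrt w}\Bigr)^s\le w^{|J|-40p}.$$
This proves \eqref{eq:prod}. Because $pR\ge k$, we conclude that
\begin{equation}\label{eq:prod2}
\|\Pi_X\sigma_J\Pi_X\|\le k^{-38p}\qquad\text{if }|J|=2p\text{ and }|X|\le2^{k-2\Delta}.
\end{equation}

\emph{Step 2: choosing the signs.} There are only $2^k$ points $\xi$, so we may impose conditions at all of them. Let $(H_{\tau i})$ be the $T\times T$ Hadamard matrix. For each $j$, Theorem~\ref{thm:hoef} finds signs $\zeta_i$ such that the $T$ functions
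$$\sigma_j^\tau=T^{-1/2}\sum_i\zeta_iH_{\tau i}F_{j,i}$$
are all bounded by $\Lambda$. At every $\xi$, the average of $\sigma_j^\tau(\xi)^2$ over $\tau$ is $1$. A second use of Theorem~\ref{thm:hoef} finds a list of $k^4$ values of $\tau$ over which this average is within $8/\sqrt k$ of $1$ at every $\xi$.

Split $[tp]$ into $t$ sets $J_1,\dots,J_t$ of size $p$. For $a\in[t]$, let $\phi_{a,1},\phi_{a,2},\dots$ be the $k^{4p}$ functions $k^{-2p}\prod_{j\in J_a}\sigma_j^{\tau_j}$, where each $\tau_j$ ranges over its list. Then
$$\tfrac12\le\sum_\mu\phi_{a,\mu}(\xi)^2\le2\qquad\text{for all }\xi .$$

\emph{Step 3: bounded matrices.} For each $a$, define $k\times k$ matrices
$$W_a(\xi)=k^{-1/2}\sum_\mu\phi_{a,\mu}(\xi)\,B_\mu ,$$
where the $B_\mu$ are sign matrices to be chosen. Let $\mathcal N$ be an explicit $1/4$-net of the unit sphere of $\R^k$, of size $2^{O(k)}$. For independent uniform signs and $x,x'\in\mathcal N$, we have $\E\exp(k\langle x,W_a(\xi)x'\rangle)\le\exp(k)$ and $\E\|W_a(\xi)\|_F^2\ge k/2$. So, for a large constant $C_1$, the quantity
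$$\sum_{\xi,x,x'}\exp\bigl(k\langle x,W_a(\xi)x'\rangle-C_1k\bigr)-\frac1k\E_\xi\|W_a(\xi)\|_F^2$$
has expectation at most $-1/4$. Its conditional expectations can be computed in time $2^{O(k)}$. Fixing one sign at a time, we make it at most $-1/5$.

This gives $\E_\xi\|W_a(\xi)\|_F^2\ge k/5$. Let $m_a=\max_\xi\|W_a(\xi)\|$. Some triple has $\langle x,W_a(\xi)x'\rangle\ge m_a/2$, so $\exp(k(m_a/2-C_1))\le m_a^2$. Therefore $m_a\le3C_1$.

\emph{Step 4: the subspace.} Stack $W_1(\xi),\dots,W_t(\xi)$ into a $tk\times k$ matrix $W(\xi)$. Acting in the Hadamard basis, these define a map $W:\R^{G\times[k]}\to\R^{G\times[tk]}$. Its $k2^k$ squared singular values have mean at least $t/5$ and are at most $9C_1^2t$. So at least $k2^k/C$ of them exceed $t/10$. Choose a threshold in $[t/20,t/10]$ that lies in a gap between them, so that rounding does no harm. Let $E$ be the span of the left singular vectors above the threshold. The projection onto $E$ satisfies $P_E\preceq(20/t)WW^T$.

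Let $|X|\le2^{k-2\Delta}$ and restrict $WW^T$ to the coordinates $X\times[tk]$. Its $t$ diagonal blocks have norm at most $9C_1^2$. For $a\ne a'$, each entry of $W_a(\xi)W_{a'}(\xi)^T$ is a combination of the products $\phi_{a,\mu}\phi_{a',\mu'}$ with coefficients in $[-1,1]$. By \eqref{eq:prod2} with $J=J_a\cup J_{a'}$, the restricted block has norm at most $k\cdot k^{4p}\cdot k^{-38p}\le1/t$. Thus every unit vector of $E$ has energy at most $20(9C_1^2+1)/t$ on any set of $2^{k-2\Delta}$ coordinates.

Given $r$, take the least $k$ with $k2^k/C\ge r$, and map $\R^r$ isometrically into $E$. Then $n=tk2^k=O(tr)$ and $k=b-O(\log b)$. The theorem follows with $c=c_0/2$.
\end{proof}

\section{Discussion}\label{sec:disc}

The proof of Theorem~\ref{thm:up} exploits a gap between two notions of degree. The Fourier expansion of $\psi$ has average degree $q/2$, yet $0.4q$-wise independence of its inputs already makes it nearly unbiased. Composition raises the ratio to $(5/4)^h$. The large degree is used in Lemma~\ref{lem:absorb}, where it makes the support shrink quickly. The small degree is used in Lemma~\ref{lem:clean}, where the density $2^{-\Delta}$ of $X$ pays for only a few independent bits.

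Several ideas come from earlier work.
\begin{itemize}
\item The recursion through extractors is Indyk's \cite{Indyk}. Taking a seed from the source itself goes back to block-source extraction \cite{NZ}.
\item The subspaces $K_y$ come from the expanders of \cite{GUV}, whose linearity was noted in \cite{Cheraghchi}.
\item Reading different chains at different steps adapts alternating and look-ahead extraction \cite{DP,DW}, as used in correlation breakers \cite{Cohen}.
\item Sums of bits with limited independence, taken modulo an integer, are studied in \cite{BHLV}.
\end{itemize}
The closest result to Theorem~\ref{thm:up} that we know is the explicit restricted isometry of K\"ummerle and Mixon \cite{KM}, which has $m$ rows and sparsity $m^{2/3-o(1)}$. Theorem~\ref{thm:up} bounds energy from above only, but it does so at nearly linear sparsity.

We fall short of constant redundancy with no randomness, because each of the $L^{1+o(1)}$ steps costs a factor $t^{O(1)}$. The constants are also far too large for numerical experiments.

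\section{Matched Subspace Detection}\label{sec:detect}

Let $\Phi$ be an isometry from $\R^r$ onto a subspace $E$ given by Theorem~\ref{thm:main} with $\varepsilon\le0.01$. A signal $z$ is stored as $v=\Phi z$. For an arbitrary subspace $S_0\subset\R^r$, we wish to decide whether $z\in S_0$, that is, whether $v$ lies in $S=\Phi S_0$. We observe the entries in a set $\Omega$ with $|\Omega|\ge n/2$. This set may be chosen with knowledge of $\Phi$, $S_0$ and $z$.

For $y\in E$, Cauchy--Schwarz gives $\|y\|_1\le\sqrt{n}\,\|y_\Omega\|_2+\sqrt{n/2}\,\|y\|_2$. By \eqref{eq:euclid}, $\|y_\Omega\|_2\ge0.08\|y\|_2$. The residual used in \cite{BRN} is $\|v_\Omega-P_{S_\Omega}v_\Omega\|_2=\min_{x\in S}\|(v-x)_\Omega\|_2$, and $v-x\in E$ for every $x\in S$. Therefore
$$0.08\,\|z-P_{S_0}z\|_2\le\|v_\Omega-P_{S_\Omega}v_\Omega\|_2\le\|z-P_{S_0}z\|_2$$
for all $z$, $S_0$ and $\Omega$ at once, with no coherence assumption.

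Suppose noise of norm at most $\tau$ is added to $v_\Omega$, and we declare $z\notin S_0$ when the residual exceeds $\tau$. There are no false alarms, and every signal at distance more than $25\tau$ from $S_0$ is detected.

\section{Conclusion}

Almost Euclidean subspaces can be constructed deterministically with redundancy $\exp((\log\log\log r)^{1+o(1)})$, and with constant redundancy from $2^{(\log r)^\eta}$ random bits. Encoding into such a subspace makes the incomplete-data residual reliable whichever half of the entries is lost. Whether the remaining redundancy can be removed deterministically is open.

\appendices

\section{Useful Results}

\begin{theorem}[\cite{GUV}]\label{thm:guv}
Let $\F$ be a finite field, let $f_0$ be an irreducible polynomial of degree $n_0$ over $\F$, and let $H,m_0$ be positive integers. For a polynomial $f$ of degree less than $n_0$ and $y\in\F$, put $\mathcal L_y(f)=\bigl((f^{H^j}\bmod f_0)(y)\bigr)_{0\le j<m_0}$. Every set $Y$ of at most $H^{m_0}$ such polynomials satisfies
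$$\sum_{y\in\F}|\mathcal L_y(Y)|\ge(|\F|-n_0Hm_0)\,|Y| .$$
\end{theorem}

\begin{theorem}\label{thm:ext}
For $\kappa\le g$ there are explicit $(\kappa,\varepsilon)$-extractors on $\{0,1\}^g$ with (i) output length $\lfloor\kappa/2\rfloor$ and seed length $O(\log(g/\varepsilon))$ \cite{GUV}, and with (ii) output length $\kappa$ and seed length $O(\log^4(g/\varepsilon))$ \cite{RRV}.
\end{theorem}

The next result is Milman's form of Dvoretzky's theorem for two particular norms; see \cite{FLM} and \cite[Sec.~3]{IS}.

\begin{theorem}\label{thm:dv}
Let $t$ be a large integer. Each of the following holds with probability at least $1-1/t$.

(i) For a suitable $A=O(t^3r)$, a random $r$-dimensional subspace of $(\R^{t^2})^A$ satisfies $\sum_\alpha\|y_\alpha\|_2\ge(1-2/t^2)\sqrt A\,\|y\|_2$ for all its vectors $y$.

(ii) For a suitable $n=O(t^5)$, a random $t^2$-dimensional subspace of $\R^n$ satisfies \eqref{eq:euclid} with $\varepsilon=2/t$.

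The subspaces can be sampled with a number of random bits polynomial in the ambient dimension.
\end{theorem}

\begin{theorem}[Hoeffding's inequality by conditional expectations \cite{Raghavan}]\label{thm:hoef}
Let $\zeta_1,\zeta_2,\dots$ be finitely many independent variables, each uniform on a finite set. Consider $N$ sums $\sum_if_{j,i}(\zeta_i)$ with $\E f_{j,i}=0$ and $\sum_i\max|f_{j,i}|^2\le1$. Given the tables of the $f_{j,i}$, one can find in deterministic polynomial time an outcome for which every sum has absolute value at most $2\sqrt{\ln2N}$.
\end{theorem}

\section{Supporting Lemmas and Proofs}

\begin{proof}[Proof of Lemma~\ref{lem:hash}]
Use Theorem~\ref{thm:guv} with
$$|\F|=2^\ell,\qquad n_0=\lceil k/\ell\rceil,\qquad H=2^{\ell-\lfloor\gamma\ell/8\rfloor},\qquad m_0=\lfloor(k-\Delta/4)/\ell\rfloor,$$
and embed $G$ linearly in the space of polynomials. Since $H$ is a power of two, each $\mathcal L_y$ is $\F_2$-linear. Let $K_y$ be its kernel in $G$, which has dimension at least $k-m_0\ell\ge\Delta/4$.

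We have $\log H^{m_0}\ge(k-3\Delta/8)(1-\gamma/8)\ge k-\Delta/2$. So every $Y\subset X$ satisfies $\sum_y|\mathcal L_y(Y)|\ge(1-\epsilon(\ell)/2)2^\ell|Y|$. Say that $a\in Y$ \emph{collides} at $y$ if $a+K_y$ contains another point of $Y$. At most $\epsilon(\ell)2^\ell|Y|$ pairs $(a,y)$ collide. Hence, if $Y$ is nonempty, some $a\in Y$ collides at no more than an $\epsilon(\ell)$ fraction of the $y$. If $Y$ is $U$-invariant, all points of $a+U$ collide at the same $y$.

Start with $Y=X$. Put this coset $a+U$ into $X_y$ for every $y$ at which it does not collide, delete it from $Y$, and repeat. Of two distinct points of $X_y$, one was deleted while the other was still present. So they do not differ by an element of $K_y$.
\end{proof}

The other two lemmas rest on two auxiliary facts. Let $\delta=1/700$. Call a random sign vector \emph{$N$-unbiased} if $|\E\prod_{l\in I}z_l|\le\delta^{|I|}$ whenever $|I|\le N$.

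\begin{lemma}\label{lem:bias}
If $z$ is $0.4qN$-unbiased, then the values of $\psi$ on disjoint groups of its coordinates are $N$-unbiased.
\end{lemma}

\begin{proof}
Take $s$ of the groups, where $1\le s\le N$. They contain $m=sq$ variables. Write each sine in terms of exponentials. The product of the $s$ values of $\psi$ is then a combination of functions $\exp(\frac{\mathrm i\pi}4\sum\pm z_l)$, whose coefficients have absolute values summing to $2^{s/2}$. Changing signs of variables preserves the hypothesis. So it suffices to bound $\E\varphi_m^2$, where
$$\varphi_l=\prod_{l'\le l}\Bigl(\cos\frac\pi8+\mathrm i\,z_{l'}\sin\frac\pi8\Bigr).$$

Let $j=\lfloor m/5\rfloor$, and let $B$ be the part of $\varphi_m$ of degree at most $j$. Let $D_l$ be $\sin(\pi/8)$ times the part of $\varphi_{l-1}$ of degree exactly $j$. Multiply the factors one at a time and truncate at degree $j$. Step $l$ discards $\mathrm iz_lD_l$, and the later factors have modulus one. Hence $|\varphi_m-B|\le\sum_l|D_l|$ at every point.

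The uniform mean of $|D_l|^2$ is the probability that success number $j+1$ occurs at time $l$, in independent trials with success probability $\sin^2(\pi/8)<0.1465$. By Hoeffding's inequality these means sum to at most $\epsilon^2$, where $\epsilon=\exp(-m/350)$. At every point,
$$|\varphi_m^2-B^2|\le2|\varphi_m-B|+|\varphi_m-B|^2\le Q:=\epsilon+\frac{2m}\epsilon\sum_l|D_l|^2 .$$
The polynomial $Q$ is nonnegative and has uniform mean at most $3m\epsilon$. So all Fourier coefficients of $Q$ and of $\varphi_m^2-B^2$ are at most $3m\epsilon$ in modulus. Those of $\varphi_m^2$ have modulus $2^{-m/2}\le\epsilon$, so those of $B^2$ are at most $4m\epsilon$.

Both $B^2$ and $Q$ have degree at most $2j\le0.4qN$. For the given distribution of $z$, therefore,
$$|\E\varphi_m^2|\le|\E B^2|+\E Q\le7m\epsilon(1+\delta)^m\le7m\exp(-m/700).$$
The product of the $s$ values of $\psi$ thus has mean at most $\bigl(7\sqrt2\,q\exp(-q/700)\bigr)^s\le\delta^s$ in modulus.
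\end{proof}

\begin{lemma}\label{lem:cells}
Take $X$, $J$, $(i_j)$ and $X^0$ as in Lemma~\ref{lem:clean}. Let $I$ be a nonempty set of input bits of the functions $F_{j,i_j}$, $j\in J$, and let $z_I$ be their product. Assume $\beta:=|I|D\le\Delta/4$. Then the values of $\xi$ can be partitioned into at most $2^{D/20}$ cells $\omega$, each with a subspace $V^\omega\subset G$ and a set $X^\omega\subset X^0$, such that:

(i) $\sum_\omega\|\1_\omega\Pi_{X^0\setminus X^\omega}v\|_2^2\le2^{-50pM}\|v\|_2^2$ for every $v$ supported on $X^0$;

(ii) $\1_\omega z_I$ has spectrum in $V^\omega$, and if $X^\omega\ne\emptyset$ its Fourier coefficients are at most $2^{-0.45\beta}$ in modulus;

(iii) each coset of $V^\omega$ contains at most $2^{0.1\beta}$ points of $X^\omega$.

Consequently, for every $v$ supported on $X^0$,
\begin{equation}\label{eq:bias}
|\langle v,z_Iv\rangle|\le2^{-20pM}\|v\|_2^2 .
\end{equation}
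\end{lemma}

\begin{proof}
Throughout, $e$ ranges over the chains owned by $J$. A \emph{history} $\omega_s$ specifies $y_{e,s'}$ for all $e$ and all $1\le s'\le s$. The cells are the histories $\omega_\Gamma$, and there are at most $2^{\Gamma^2\ell}$ of them.

Let $A_{e,s}$ be the span of the $\ell$ vectors used to read $y_{e,s}$. Let $V_e\subset K_{y_{e,e}}$ be the span of the groups of basis vectors that chain $e$ contributes to $z_I$. Then $\sum_e\dim V_e=\beta$, and chains with the same owner have the same $\dim V_e$. Put $U_0=0$ and
$$U_s=\sum_e\sum_{s'\le s}A_{e,s'}+\sum_{e<s}V_e .$$
The subspace $U_s$ is determined by $\omega_{s-1}$. The function $\1_{\omega_s}$ is the indicator of an affine subspace, or is zero, and its spectrum lies in $U_s$. By \eqref{eq:par}, $|X+U_s|\le2^{k-\Delta/2}$. Lemma~\ref{lem:hash} therefore gives sets
$$Y_{e,s}=(X+U_s)_{y_{e,s}},\qquad0\le s\le\Gamma .$$
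The set $Y_{e,s}$ is $U_s$-invariant and $K_{y_{e,s}}$-separated. It depends only on $\omega_{s-1}$ and $y_{e,s}$.

Divide $X^0$ into at most $2^\Gamma$ classes according to the set of \emph{good} chains $\{e:a\in Y_{e,0}\}$ of a point $a$. By cleanliness, the chains that are not good have $\sum\dim V_e\le\beta/20$. Fix a class $B_0$, and define $B_s=B_{s-1}\cap\bigcap_{e\text{ good}}Y_{e,s}$, which depends on $\omega_s$. We let $X^\omega$ be the union of the sets $B_\Gamma$ over the classes.

\emph{Proof of (i).} Let $v$ be supported on $B_0$, and put $v_{\omega_s}=\1_{\omega_s}\Pi_{B_s}v$. Since $\1_{\omega_s}$ commutes with the projections onto the $Y_{e,s}$, the vector $v_{\omega_s}$ is obtained from $\1_{\omega_s}v_{\omega_{s-1}}$ by applying these projections. Hence $\sum_{\omega_s}\|v_{\omega_s}\|_2^2\le\|v\|_2^2$ for every $s$. The same commutation gives
$$\sum_{\omega_s}\|\1_{\omega_s}\Pi_{B_{s-1}\setminus B_s}v\|_2^2\le\sum_{e\text{ good}}\ \sum_{\omega_{s-1}}\ \sum_{y\in\{0,1\}^\ell}\bigl\|\1_{\{y_{e,s}=y\}}\,\Pi_{G\setminus(X+U_s)_y}\,v_{\omega_{s-1}}\bigr\|_2^2 .$$
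Here we used a union bound over $e$ and then summed over the strings of the other chains at step $s$. For fixed $\omega_{s-1}$, the function $\1_{\{y_{e,s}=y\}}$ is the indicator of $\ell$ independent linear equations, and its spectrum is $A_{e,s}$.

The vector $v_{\omega_{s-1}}$ is supported on $B_{s-1}+U_{s-1}\subset Y_{e,s-1}$, which is $A_{e,s}$-separated. On any vector with this support, $\1_{\{y_{e,s}=y\}}$ multiplies the squared norm by exactly $2^{-\ell}$. Each point of the support lies in $X+U_s$, so it is outside $(X+U_s)_y$ for at most $\epsilon(\ell)2^\ell$ values of $y$. The displayed sum is thus at most $\Gamma\epsilon(\ell)\|v\|_2^2$.

The left side is unchanged if we refine $\omega_s$ to full histories. The triangle inequality over the $\Gamma$ steps and over the classes now gives (i) with constant $2^\Gamma\Gamma^3\epsilon(\ell)\le2^{-50pM}$.

\emph{Proof of (ii) and (iii).} Let $V_{<e}=\sum_{e'<e}V_{e'}$ and $V=\sum_eV_e$. Suppose $B_\Gamma\ne\emptyset$ and $e$ is good. Then $B_\Gamma$ lies in $Y_{e,e}$, which is $V_{<e}$-invariant and $V_e$-separated. This forces $V_e\cap V_{<e}=0$. It also forces the points of $B_\Gamma$ in one coset of $V_{<e}+V_e$ to lie in a single coset of $V_{<e}$. Going through the chains in order, we find that $\dim V\ge0.95\beta$ and that each coset of $V$ contains at most $2^{\beta/20}$ points of $B_\Gamma$.

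Let $V^\omega=V+\sum_{e,s}A_{e,s}$. Each of its cosets contains at most $2^{\beta/20+\Gamma^2\ell+\Gamma}\le2^{0.1\beta}$ points of $X^\omega$. This is (iii).

On the cell $\omega$, the function $z_I$ agrees with a fixed product of $\beta/d$ quadratic characters. The Fourier transform of each has modulus $2^{d/2}$ times the uniform distribution on the span of its $d$ vectors. By convolution, the Fourier transform of the product is at most $2^{\beta/2}$ times the uniform distribution on $V$. This is at most $2^{-0.45\beta}$. The Fourier coefficients of $\1_\omega$ have absolute sum at most one and are supported on $\sum A_{e,s}$. This gives (ii).

\emph{Proof of \eqref{eq:bias}.} For a unit vector $v$, write $\langle v,z_Iv\rangle=\sum_\omega\langle\1_\omega v,z_I\1_\omega v\rangle$. By (i), replacing $v$ with $\Pi_{X^\omega}v$ in each term changes the sum by at most $3\cdot2^{-25pM}$. By (ii) and (iii), the matrix $\Pi_{X^\omega}\1_\omega z_I\Pi_{X^\omega}$ is block diagonal over the cosets of $V^\omega$ and has norm at most $2^{-0.35\beta}$. These terms total at most $2^{-0.3D}$, and \eqref{eq:par} finishes the proof.
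\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:clean}]
Let $v$ be a unit vector supported on $X^0$, and draw $\xi$ according to its squared Hadamard coefficients. By \eqref{eq:par}, Lemma~\ref{lem:cells} applies to every nonempty set of at most $(0.4)^h|J|M$ input bits. There are at most $2pM$ input bits, and $2^{-20pM}\le\delta^{2pM}$. So the input bits are $(0.4q)^hs_0|J|$-unbiased.

Apply Lemma~\ref{lem:bias} $h$ times. The outputs of the $s_0|J|$ trees are then $s_0|J|$-unbiased. Their product is $\prod_{j\in J}F_{j,i_j}$, so
$$\Bigl|\Bigl\langle v,\prod_{j\in J}F_{j,i_j}v\Bigr\rangle\Bigr|\le\delta^{s_0}\le T^{-p-1}.$$
The matrix is symmetric, so this bounds its norm on $X^0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:absorb}]
Write $F_i=F_{j,i}$. On each of at most $2^{\Gamma^2\ell}$ histories, $F_i$ depends on at most $MD$ linear forms in $\xi$. Its spectrum therefore has at most $2^{2\Gamma^2\ell+MD}$ points. Let $X^+$ be the sum of $X$ and the union of these $T$ spectra. Then $|X^+|\le2^{k-\Delta}$, and every $F_iv_i$ is supported on $X^+$. Define clean indices and the projections $P_i$ relative to $X^+$.

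We first show that $\Psi$ has little weight at low degree. The squared Fourier coefficients of a $\pm1$-valued function define a random set of variables. For $\psi$ it is a uniform subset of odd size, so its mean size is $q/2$. Since $\psi$ has mean zero, the set for a tree is obtained by choosing such a subset at the root and continuing independently at each chosen child. Its mean size is $(q/2)^h$. The size of the set for $\Psi$ is a sum of $s_0$ independent variables in $[0,q^h]$, and its mean is $2^{-h}M$. Call $I$ \emph{large} if $|I|\ge2^{-h-1}M$. Hoeffding's inequality gives
\begin{equation}\label{eq:low}
\sum_{I\text{ not large}}\hat\Psi(I)^2\le\exp(-s_04^{-h}/2)\le T^{-8}.
\end{equation}

For each $i$ and each large set $I$ of input bits of $F_i$, apply Lemma~\ref{lem:cells} to $X^+$ with $J=\{j\}$. Here $4R\le\beta\le\Delta/4$ by \eqref{eq:par}. For each cell $\omega$, put into $X^-$ those points of $X^\omega$ whose coset of $V^\omega$ contains more than $2^{\beta/2}$ points of $X$. There are at most $2^{-\beta/2}|X|$ such cosets. By (iii), they contribute at most $2^{-0.4\beta}|X|\le2^{-D/10-R}|X|$ points. There are at most $T\,2^M2^{D/20}\le2^{D/10}$ triples $(i,I,\omega)$, so $|X^-|\le2^{-R}|X|$.

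Let $x$ be a unit vector supported on $X^+\setminus X^-$, and put $x_i=x-P_ix$. Split $F_i=\sum_I\hat\Psi(I)z_I$ according to whether $I$ is large. For the sets that are not large, \eqref{eq:bias} and \eqref{eq:low} give
$$\Bigl\|\sum_{I\text{ not large}}\hat\Psi(I)z_Ix_i\Bigr\|_2^2\le T^{-8}+2^M2^{-20pM}\le2T^{-8}.$$

For large $I$, part (i) shows that $z_Ix_i$ is within $2^{-25pM}$ of $\sum_\omega\1_\omega z_I\Pi_{X^\omega\setminus X^-}x_i$. The matrix $\Pi_X\1_\omega z_I\Pi_{X^\omega\setminus X^-}$ is block diagonal over the cosets of $V^\omega$. Each nonzero block has at most $2^{\beta/2}$ rows and $2^{0.1\beta}$ columns, and its entries are at most $2^{-0.45\beta}$. So its norm is at most $2^{-0.15\beta}$. Summing over the cells,
$$\|\Pi_Xz_Ix_i\|_2\le2^{-25pM}+2^{-D/10}.$$
Summing over the at most $2^M$ large sets and adding the first part gives $\|\Pi_XF_ix_i\|_2\le3T^{-4}$.

Since $\|F_i\|=1$, it follows that $\|\Pi_XF_ix\|_2\le\|P_ix\|_2+3T^{-4}$. By Cauchy--Schwarz and \eqref{eq:few},
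$$\Bigl|\Bigl\langle x,\frac1{\sqrt T}\sum_iF_iv_i\Bigr\rangle\Bigr|\le\Bigl(\sqrt{w/T}+3T^{-4}\Bigr)\Bigl(\sum_i\|v_i\|_2^2\Bigr)^{1/2}.$$
Taking the supremum over $x$ completes the proof.
\end{proof}

\end{document}
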